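# Optimal observation domains for waves with random data: there is no relaxation gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the best placement of a sensor of prescribed volume fraction $L$ for the wave and Schrödinger equations. For random initial data, the problem is to maximize the least mass that an eigenfunction of the Laplacian puts on the sensor. Privat, Trélat and Zuazua showed that the supremum is $L$ under equidistribution and boundedness assumptions on the eigenfunctions, and left the general case open. We prove that it is $L$ on every bounded domain and every closed manifold. The proof rests on a semiclassical commutator estimate and a separation of scales. It also gives the optimal deterministic observability constant of the Schrödinger equation, and the optimal decay rate of waves damped on a set of given volume, up to critical damping.

## 1. Introduction

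Sensors and dampers usually cover only part of a vibrating body, and choosing that part is a shape optimization problem. For the wave equation, the geometric control condition [1] tells which regions observe every solution. It does not tell which region of a given volume does so best.

There are two common models, depending on what is known about the initial data. The worst-case model maximizes the usual observability constant. The statistical model, introduced by Privat, Trélat and Zuazua [12], averages over data with uncorrelated Fourier coefficients. It leads to the functional

$$J(\omega)=\inf_j\int_\omega|\phi_j|^2,\qquad \omega\subset\Omega,\quad |\omega|=L|\Omega|,$$

where $(\phi_j)$ is an orthonormal basis of eigenfunctions of the Laplacian on $\Omega$. The same functional appears in the work of Hébrard and Henrot [5] on optimal damping.

If sets are replaced by densities, the constant density is optimal and the value is $L$. But $J$ is only upper semicontinuous for the weak-$*$ topology, so sets might do strictly worse. This leads to the question: *is the supremum of $J$ over sets always equal to $L$?*

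The answer is known to be yes on an interval [11]. In [12] it is proved on the disk, and on domains whose eigenfunctions satisfy a quantum ergodicity condition together with uniform $L^p$ bounds. The general question is left open there; see also [15]. In a related direction, Humbert, Privat and Trélat [6] showed that fine random checkerboards on the flat two-dimensional torus give every ray nearly the same share of time. That is a statement about the limit of infinite frequency. To our knowledge the question has remained open, although we have not surveyed the most recent preprints on it.

Our answer is as follows: *on any domain, a single set of volume fraction $L$ carries a proportion arbitrarily close to $L$ of the mass of every eigenfunction, at every frequency.* Neither the geodesic flow nor the regularity of the boundary plays a role. For Schrödinger's equation, the worst-case model has the same optimal value as the statistical one.

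Our formulation resembles that of Dambrine, Dapogny and Harbrecht [4]. They observe that the mean of a quadratic cost depends only on the diagonal of the two-point correlation of the state, and that this correlation solves a deterministic tensorized equation. They use the equation to compute the cost. We design a set on which all solutions of an analogous equation have nearly the same cost.

Section 2 outlines the method. Section 3 contains the estimates on correlations, and Section 4 the construction. Section 5 treats three design problems. Section 6 gives a randomized construction on closed manifolds, whose perimeter is optimal up to a logarithm on the sphere.

## 2. An informal outline of the method

Let $y$ solve $i\partial_ty=-\Delta y$ with $y(0)=\sum_jc_j\phi_j$, where $\mathbb E(c_i\bar c_j)=0$ for $i\ne j$. The two-point correlation

$$\operatorname{Cor}(y)(x,x')=\mathbb E\big(y(t,x)\overline{y(t,x')}\big)=\sum_j\mathbb E|c_j|^2\,\phi_j(x)\overline{\phi_j(x')}$$

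does not depend on time, and

$$\mathbb E\int_0^T\!\!\int_\omega|y|^2=T\int_\omega\operatorname{Cor}(y)(x,x)\,dx. \tag{2.1}$$

Thus $TJ(\omega)$ is the best constant in a lower bound for (2.1) by $\mathbb E\|y(0)\|^2$. Moreover,

$$(\Delta\otimes I-I\otimes\Delta)\operatorname{Cor}(y)=0. \tag{2.2}$$

The eigenvalues do not appear in (2.2), so this one equation constrains all frequencies.

Put $V=1_\omega-L$. If the kernel $V(x)\delta(x-x')$ is almost in the range of the operator in (2.2), then $V$ almost annihilates the diagonal of every solution. For short waves, this operator acts as the derivative along geodesics. So we need $V$ to have small integrals along all geodesic segments.

Periodic designs fail. On $(0,\pi)^2$, the stripes $\{\operatorname{dist}(Nx_1,\pi\mathbb Z)<L\pi/2\}$ capture only the proportion $L-\sin(\pi L)/\pi$ of the mass of $\sin(Nx_1)\sin x_2$, for every $N$. We use instead the rings of a Fresnel zone plate, which no geodesic can follow.

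Fine rings behave like the density $L$ for long waves and for very short waves, but an intermediate band of frequencies escapes both arguments. We therefore cut the domain into tiny cells, and give them rings of such different widths that their bands are disjoint. A given wave is then uncontrolled in one cell at most, and no wave has much mass in a tiny cell.

## 3. Setting and analysis of correlations

In Sections 3 and 4, $\Omega$ is any smooth Riemannian manifold without boundary, for example an open subset of $\mathbb R^d$. No boundary condition is imposed. Integrals use the Riemannian volume, $\|\cdot\|$ is the norm of $L^2(\Omega)$, and geodesics have unit speed.

### 3.1. Quasimodes and their correlations

**Definition 1.** For $k\ge1$ and $u\in L^2(\Omega)$ with $\Delta u\in L^2(\Omega)$, set

$$\|u\|_k^2=\|u\|^2+k^{-2}\|\Delta u+k^2u\|^2.$$

For a bounded real function $V$, set

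$$[V]_k=\sup\Big\{\Big|\int V|u|^2\Big|:\ \|u\|_k\le1\Big\}.$$

Taking expectations gives $|\int V\operatorname{Cor}(u)(x,x)\,dx|\le[V]_k\,\mathbb E\|u\|_k^2$ for random $u$. It therefore suffices to study correlations of rank one.

The quantity $[\cdot]_k$ is a seminorm bounded by $\|\cdot\|_\infty$, and $|V|\le W$ implies $[V]_k\le[W]_k$. A normalized eigenfunction with eigenvalue $\lambda\ge0$ satisfies $\|\phi\|_k^2\le2$ for $k=\max(1,\sqrt\lambda)$.

Fix an open set $U\Subset\Omega$, and $\ell>0$ such that the closed $3\ell$-neighbourhood of $U$ is compact.

**Lemma 1.** *Let $V_N$ be uniformly bounded, supported in $U$, and weak-$*$ convergent to $0$. Then $\sup_{1\le k\le K}[V_N]_k\to0$ for every $K$.*

*Proof.* If $\|u\|_k\le1$ and $k\le K$, then $\|\Delta u\|\le2K^2$. By interior elliptic regularity and Rellich's theorem, the functions $|u|^2$ form a relatively compact subset of $L^1(U)$. Bounded weak-$*$ convergence is uniform on such sets. ∎

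### 3.2. The tensorized equation at high frequency

Let $\|V\|_{\rm ray}$ be the supremum of $|\int_\gamma V|$ over geodesic segments $\gamma$ of length at most $\ell$.

Put $D_h=-h^2\Delta-1$, with principal symbol $p=|\xi|^2-1$ and Hamiltonian vector field $H_p$. We use the standard semiclassical calculus [17, Theorem 4.23 and Chapter 14]. Symbols supported over a fixed compact set have a quantization $\operatorname{Op}$, with kernels compactly supported in $\Omega\times\Omega$, such that for $0<h\le1$:

- $\|\operatorname{Op}(b)\|\le C\sup|b|+O(h^{1/2})$;
- $\frac ih[D_h,\operatorname{Op}(b)]=\operatorname{Op}(H_pb)+O(h)$ if $b$ has compact support;
- $\operatorname{Op}(q)D_h=\operatorname{Op}(qp)+O(h)$ if $q$ has order $-2$;
- $\operatorname{Op}(V)=V+O(h)$ if $V$ depends only on $x$.

The remainders are in operator norm on $L^2$, and are controlled by finitely many seminorms of the symbols. The next proof is a quantitative form of the classical argument for the invariance of semiclassical measures.

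**Proposition 2.** *There are $C$ and $m$ such that, for all $V\in C_c^\infty(U)$ and $k\ge1$,*

$$[V]_k\le C\|V\|_{\rm ray}+Ck^{-1/2}\|V\|_{C^m}.$$

*Proof.* Let $h=1/k$ and $\|u\|_k\le1$, so that $\|u\|\le1$ and $\|D_hu\|\le h$. The correlation $u\otimes\bar u$ satisfies

$$(D_h\otimes I-I\otimes D_h)(u\otimes\bar u)=D_hu\otimes\bar u-u\otimes\overline{D_hu}.$$

Testing against the kernel of $B=\operatorname{Op}(b)$ gives

$$\big|\langle[D_h,B]u,u\rangle\big|=\big|\langle Bu,D_hu\rangle-\langle BD_hu,u\rangle\big|\le2h\|B\|. \tag{3.1}$$

For a unit covector $z$, let $\gamma_z$ be the geodesic with initial condition $z$. Define

$$b(z)=\int_0^\ell\Big(1-\frac t\ell\Big)V(\gamma_z(t))\,dt,\qquad r(z)=\frac1\ell\int_0^\ell V(\gamma_z(t))\,dt.$$

Both are understood to vanish at distance greater than $\ell$ from $U$. We have $|r|\le\|V\|_{\rm ray}/\ell$. We also have $|b|\le\|V\|_{\rm ray}$, since $b$ is the average over $s\in(0,\ell)$ of $\int_0^sV(\gamma_z(t))\,dt$.

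Extend $b$ and $r$ by homogeneity of degree zero, and multiply them by a fixed cutoff in $|\xi|$ equal to $1$ near $|\xi|=1$. On $\{p=0\}$, the field $\frac12H_p$ generates the geodesic flow, so integration by parts gives $\frac12H_pb=r-V$ there. Hence

$$V=r-\tfrac12H_pb+qp$$

for a symbol $q$ of order $-2$. Each seminorm of $b$, $r$ and $q$ is bounded by a $C^m$ norm of $V$. Quantizing this identity, we obtain

$$V=\operatorname{Op}(r)-\frac i{2h}[D_h,B]+\operatorname{Op}(q)D_h+O(h\|V\|_{C^m}).$$

Apply it to $u$, take the scalar product with $u$, and use (3.1) and the norm bound for $\operatorname{Op}$. ∎

### 3.3. Discontinuous weights and small balls

Call a compact set *ray-null* if it meets every geodesic segment in a set of length zero.

**Lemma 3.**

1. *Let $V$ be bounded, compactly supported in $U$, and continuous outside a ray-null set $Z\subset U$. Then $\limsup_{k\to\infty}[V]_k\le C\|V\|_{\rm ray}$, with $C$ as in Proposition 2.*
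2. *If $F\subset U$ is compact, then $\sup_{x\in F}\sup_{k\ge1}[1_{B(x,\delta)}]_k\to0$ as $\delta\to0$.*

*Proof.* (1) For continuous $V$, use Proposition 2 and uniform approximation. In general, let $\theta_j=\max(0,1-j\operatorname{dist}(\cdot,Z))$.

The functions $z\mapsto\int_0^\ell\theta_j(\gamma_z(t))\,dt$ are continuous, supported in a fixed compact set, and decrease to zero pointwise. By Dini's theorem, $\|\theta_j\|_{\rm ray}\to0$. The function $V(1-\theta_j)$ is continuous, and $|V\theta_j|\le\|V\|_\infty\theta_j$. Therefore

$$\limsup_{k\to\infty}[V]_k\le C\|V\|_{\rm ray}+2C\|V\|_\infty\|\theta_j\|_{\rm ray},$$

and we let $j\to\infty$.

(2) Fix $\varepsilon>0$ and $x\in F$, and take $Z=\{x\}$ above. Since $1_{B(x,r)}\le2\theta_j$ for $r\le1/(2j)$, there are $r$ and $K$ such that $[1_{B(x,r)}]_k\le\varepsilon$ for all $k\ge K$. By Lemma 1, the same bound holds for $k\le K$ after decreasing $r$. Cover $F$ by finitely many balls $B(x,r/2)$ obtained in this way, and take $\delta$ smaller than all their radii. ∎

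## 4. Construction of the observation domain

### 4.1. Rings in one cell

A geodesic ball $B(x,r)$ is *small* if $B(x,3r)\Subset\Omega$ and the function $\psi=\operatorname{dist}(x,\cdot)^2$ is smooth on $B(x,3r)$ with Hessian at least the metric. All sufficiently small radii qualify, locally uniformly in $x$.

By strict convexity, a geodesic segment of length at most $r$ meets each level set of $\psi$ in $\overline{B(x,r)}$ at most twice. These level sets are therefore ray-null.

A *cell* is a nonempty open set obtained from a small ball by intersecting it with finitely many small balls and complements of closed small balls. The boundary of a cell $Q$ is ray-null. A geodesic segment of length at most $\ell$ meets $Q$ in at most $n_Q$ intervals, for some finite $n_Q$.

**Lemma 4.** *Let $Q\Subset U$ be a cell and $\alpha\in[0,1]$. There are open sets $\omega_N\subset Q$, with boundaries contained in finitely many small geodesic spheres, such that $|\omega_N|=\alpha|Q|$ and $V_N=1_{\omega_N}-\alpha1_Q$ satisfies*

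$$V_N\overset{*}{\rightharpoonup}0,\qquad\|V_N\|_{\rm ray}\to0.$$

*Proof.* Let $\psi$ be the function attached to a small ball containing $Q$. Put

$$\omega_{N,s}=Q\cap\{N\psi\in\mathbb Z+(0,s)\},\qquad0\le s\le1.$$

For $0\le g\in L^1(Q)$, the image of $g\,dx$ under $\psi$ is absolutely continuous, because $\nabla\psi$ vanishes only at the centre. Weak convergence of periodic functions to their mean then gives $\int_{\omega_{N,s}}g\to s\int_Qg$. The convergence is uniform in $s$, by monotonicity.

The volume of $\omega_{N,s}$ is continuous in $s$. Choose $s_N$ so that $\omega_N=\omega_{N,s_N}$ has volume $\alpha|Q|$. Then $s_N\to\alpha$, and $V_N\overset{*}{\rightharpoonup}0$.

Now let $I$ be an interval on which a geodesic $\gamma$ stays in $Q$, and put $\varphi=\psi\circ\gamma$, so that $\varphi''\ge1$. The periodic function $f=1_{\mathbb Z+(0,s_N)}-s_N$ and one of its primitives are bounded by $1$.

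The set $\{|\varphi'|\le N^{-1/2}\}$ is an interval of length at most $2N^{-1/2}$. On each of the at most two remaining intervals, $1/\varphi'$ is monotone and bounded by $N^{1/2}$. Integration by parts bounds $|\int f(N\varphi)|$ there by $3N^{-1/2}$. Thus $|\int_If(N\varphi)|\le8N^{-1/2}$, and

$$\|V_N\|_{\rm ray}\le8n_QN^{-1/2}+\ell|s_N-\alpha|\to0.\qquad∎$$

### 4.2. Separating the scales

We can now prove the result on which the applications rest.

**Theorem 5.** *Let $a:\Omega\to[0,1]$ be continuous and $\varepsilon>0$. There is an open set $\omega\subset\Omega$ with $|\omega|=\int_\Omega a$ such that*

$$\Big|\int_\omega|u|^2-\int_\Omega a|u|^2\Big|\le\varepsilon\big(\|u\|^2+k^{-2}\|\Delta u+k^2u\|^2\big) \tag{4.1}$$

*for all $k\ge1$ and all $u\in L^2(\Omega)$ with $\Delta u\in L^2(\Omega)$. The boundary of $\omega$ in $\Omega$ is locally contained in a finite union of geodesic spheres.*

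*Proof.* **Step 1: one region.** Let $R$ be a cell and $\eta>0$. Choose $U$ with $R\Subset U\Subset\Omega$.

By Lemma 3(2), we can cover $\overline R$ by finitely many small balls $B_j\Subset U$ such that $\sup_k[1_{B_j}]_k\le\eta$ and $a$ oscillates by at most $\eta$ on each $B_j$. Let $Q_1,\dots,Q_n$ be the nonempty sets among

$$(R\cap B_j)\setminus\bigcup_{i<j}\overline{B_i}.$$

They are disjoint cells that cover $R$ up to a null set. Let $\alpha_j$ be the mean of $a$ on $Q_j$.

Starting from $K_0=1$, we construct sets $\omega_j\subset Q_j$ and thresholds $K_j$ by induction. Write $V_j=1_{\omega_j}-\alpha_j1_{Q_j}$. By Lemmas 4 and 1, we can choose $\omega_j$ of volume $\alpha_j|Q_j|$ with

$$\sup_{k\le K_{j-1}}[V_j]_k\le\frac\eta n,\qquad C\|V_j\|_{\rm ray}<\frac\eta n.$$

By Lemma 3(1), we can then choose $K_j>K_{j-1}$ with $[V_j]_k\le\eta/n$ for all $k\ge K_j$.

Fix $k\ge1$. At most one index $j$ satisfies $K_{j-1}<k<K_j$. For that index, $[V_j]_k\le[1_{Q_j}]_k\le\eta$. Every other index contributes at most $\eta/n$. Replacing the constants $\alpha_j$ by $a$ costs at most $\eta$ more. Thus $\omega_R=\bigcup_j\omega_j$ satisfies

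$$|\omega_R|=\int_Ra,\qquad\sup_{k\ge1}[1_{\omega_R}-a1_R]_k\le3\eta.$$

**Step 2: the whole domain.** Take a locally finite cover of $\Omega$ by small balls $B_1',B_2',\dots$, and set $R_i=B_i'\setminus\bigcup_{j<i}\overline{B_j'}$. The nonempty $R_i$ are disjoint cells covering $\Omega$ up to a null set.

Apply Step 1 to $R_i$ with $\eta=2^{-i}\varepsilon/3$, and let $\omega=\bigcup_i\omega_{R_i}$. Since $|u|^2$ is integrable, the estimates can be summed, which gives (4.1). ∎

**Remark.** Step 2 lets the design become arbitrarily fine near $\partial\Omega$. This is why boundary regularity and whispering-gallery modes cause no difficulty.

## 5. Applications to three design problems

Let $\Omega$ now be a relatively compact open subset of a smooth Riemannian manifold. This includes closed manifolds and all bounded open subsets of $\mathbb R^d$. Let $A=-\Delta$ with Dirichlet conditions, with eigenvalues $\lambda_1\le\lambda_2\le\cdots$ and any orthonormal eigenbasis $(\phi_j)$. Fix $L\in(0,1)$, and let $\mathcal U_L$ be the class of measurable subsets of volume $L|\Omega|$.

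We recall the integrated Weyl law. For every bounded measurable $b$,

$$\lambda^{-d/2}\sum_{\lambda_j\le\lambda}\int b|\phi_j|^2\longrightarrow c_d\int_\Omega b\qquad(\lambda\to\infty), \tag{5.1}$$

with $c_d>0$. Indeed, the Dirichlet heat kernel satisfies $(4\pi t)^{d/2}p_t(x,x)\to1$ pointwise as $t\to0$. The convergence is bounded, by comparison with the ambient manifold. Dominated convergence and Karamata's theorem give (5.1) for $b\ge0$, and the general case follows by linearity.

### 5.1. Random initial data

**Theorem 6.** *For every such $\Omega$ and every eigenbasis,*

$$\sup_{\omega\in\mathcal U_L}J(\omega)=L.$$

*More precisely, for each $\varepsilon>0$ there is an open $\omega\in\mathcal U_L$ such that $|\int_\omega|\phi|^2-L|\le\varepsilon$ for every normalized eigenfunction $\phi$.*

*Proof.* The second assertion is Theorem 5 with $a=L$ and tolerance $\varepsilon/2$. Conversely, $J(\omega)$ is at most the average of $\int_\omega|\phi_j|^2$ over $\lambda_j\le\lambda$. This average tends to $L$ by (5.1). ∎

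The same upper bound holds for densities of mean $L$. Hence there is no gap between the problem and its convexification.

### 5.2. Worst-case initial data

For the wave equation we assume $\lambda_1>0$, which always holds for bounded open subsets of $\mathbb R^d$. Put $\Lambda=A^{1/2}$. In the variables $v=(\Lambda y,\partial_ty)\in L^2\times L^2$, the equation $\partial_t^2y+Ay=0$ reads $\partial_tv=-iH_wv$, where

$$H_w=i\begin{pmatrix}0&\Lambda\\-\Lambda&0\end{pmatrix}.$$

The next lemma passes from frequency to time by Plancherel's theorem, as in [2, 10].

**Lemma 7.** *Suppose that $|V|\le1$ and $\sup_k[V]_k\le\varepsilon\le1$. Let $(H,W)$ be either $(A,V)$ or $(H_w,\operatorname{diag}(0,V))$. Then, for all $t\ge0$,*

$$\Big\|\int_0^te^{isH}We^{-isH}\,ds\Big\|\le46\,\varepsilon^{1/10}(1+t).$$

*Proof.* Let $R=\varepsilon^{-1/5}\ge1$ and $\tau\in\mathbb R$. Split $v\in D(H)$ as $v'+v''$, where $v'$ is its spectral component in $[\tau-R,\tau+R]$.

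In the first case, take $k^2=\max(1,\tau)$. Then $\|(A-k^2)v'\|\le R\|v'\|$.

In the second case, take $k=\max(1,|\tau|)$. Both components of $v'$ have $\Lambda$-spectrum in $\{|s-k|\le R\}$, where $|s^2-k^2|/k\le3R^2$.

In either case, $|\langle Wv',v'\rangle|\le10R^4\varepsilon\|v\|^2$. Since $\|v''\|\le R^{-1}\|(H-\tau)v\|$, we get

$$|\langle Wv,v\rangle|\le10R^4\varepsilon\|v\|^2+2\|v\|\|v''\|\le11\varepsilon^{1/5}\big(\|v\|^2+\|(H-\tau)v\|^2\big). \tag{5.2}$$

Let $\chi$ be the trapezoidal function equal to $1$ on $[0,t]$ and supported in $[-r,t+r]$. Apply (5.2), at each $\tau$, to the Fourier transform in time of $\chi(s)e^{-isH}v$. Plancherel's theorem gives

$$\Big|\int\chi^2\langle We^{-isH}v,e^{-isH}v\rangle\,ds\Big|\le11\varepsilon^{1/5}\Big(t+2r+\frac2r\Big)\|v\|^2.$$

Replacing $\chi^2$ by $1_{[0,t]}$ costs at most $2r\|v\|^2$. Take $r=\varepsilon^{1/10}$, and note that the operator to be estimated is self-adjoint. ∎

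The deterministic observability constants of the Schrödinger and wave equations are

$$C_T^S(\omega)=\inf_{\|y_0\|=1}\int_0^T\!\!\int_\omega|e^{-itA}y_0|^2,\qquad C_T^W(\omega)=\inf_{\|v(0)\|=1}\int_0^T\!\!\int_\omega|\partial_ty|^2.$$

**Theorem 8.** *For every $T>0$,*

$$\sup_{\omega\in\mathcal U_L}C_T^S(\omega)=LT.$$

*If $\lambda_1>0$, then*

$$\frac L2\Big(T-\sup_j\frac{|\sin(T\sqrt{\lambda_j})|}{\sqrt{\lambda_j}}\Big)\le\sup_{\omega\in\mathcal U_L}C_T^W(\omega)\le\frac{LT}2.$$

*Proof.* The solutions $e^{-it\lambda_j}\phi_j$ and $e^{it\sqrt{\lambda_j}}\phi_j$ give $C_T^S\le TJ$ and $C_T^W\le TJ/2$. Theorem 6 then gives the upper bounds.

By Theorem 5 and Lemma 7, the observation operator of a suitable $\omega$ is arbitrarily close in norm to $L$ times that of $\Omega$. The two suprema are therefore at least $LC_T^S(\Omega)$ and $LC_T^W(\Omega)$.

Clearly $C_T^S(\Omega)=T$. For the wave equation observed on all of $\Omega$, the modes decouple. A mode of frequency $s$ contributes the constant

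$$\min_\vartheta\int_0^T\cos^2(st+\vartheta)\,dt=\frac T2-\frac{|\sin sT|}{2s}.\qquad∎$$

### 5.3. Optimal damping

Assume $\lambda_1>0$. For $0\le b\in L^\infty(\Omega)$, let $S_b(t)$ be the contraction semigroup of

$$\partial_t^2y+Ay+b\,\partial_ty=0$$

in the variables $v$. Its decay rate is $\alpha(b)=-\lim_{t\to\infty}t^{-1}\log\|S_b(t)\|$.

The role of the mean of $b$ is known in one dimension [3] and for smooth coefficients [8, 13]. We prove the upper bound that we need for measurable coefficients.

**Theorem 9.** *If $0<\kappa L\le2\sqrt{\lambda_1}$, then*

$$\sup_{\omega\in\mathcal U_L}\alpha(\kappa1_\omega)=\frac{\kappa L}2.$$

*Proof.* **Lower bound.** Take $\omega$ from Theorem 5 with $a=L$. Put $b_1=\kappa1_\omega$, $b_2=\kappa L$, and

$$B_i(t)=e^{itH_w}\operatorname{diag}(0,b_i)e^{-itH_w},\qquad\Gamma(t)=\int_0^t(B_1-B_2).$$

Let $U_i(t,s)$ be the contractive evolution generated by $-B_i(t)$, so that $U_i(t,0)=e^{itH_w}S_{b_i}(t)$. Duhamel's formula and integration by parts give

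$$U_2(t,0)-U_1(t,0)=\Gamma(t)U_2(t,0)-\int_0^tU_1(t,s)\,(B_1\Gamma-\Gamma B_2)(s)\,U_2(s,0)\,ds.$$

By Lemma 7, $\|S_{b_1}(t)-S_{b_2}(t)\|\to0$ as $\varepsilon\to0$, for each fixed $t$.

For the constant damping $\beta=\kappa L$, a mode of frequency $s\ge\beta/2$ evolves by $e^{-\beta t/2}e^{tG}$, where $G^2=-(s^2-\beta^2/4)I$ and $\|G\|\le s+\beta/2$. It follows that $\|S_\beta(t)\|\le C(1+t)e^{-\beta t/2}$.

Given $\eta>0$, choose $t$ with $\|S_\beta(t)\|<e^{-(\beta/2-\eta)t}$. For small $\varepsilon$, the same inequality holds for $S_{\kappa1_\omega}(t)$. Submultiplicativity gives $\alpha(\kappa1_\omega)\ge\beta/2-\eta$.

**Upper bound.** We show that $\|S_b(t)\|\ge e^{-t\bar b/2}$ for all $t$, where $\bar b$ is the mean of $b$. Let $\Pi$ project onto the $n$ eigenfunctions with $\sqrt{\lambda_j}\le K$. We first claim that, in Hilbert–Schmidt norm,

$$\|(I-\Pi)b\Pi\|_{\rm HS}^2=o(n)\qquad(K\to\infty). \tag{5.3}$$

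If $b\in C_c^\infty(\Omega)$, then $\|(A-\lambda_j)(b\phi_j)\|\le C_b(1+\sqrt{\lambda_j})$. When $\sqrt{\lambda_j}\le K-R$, we have $A-\lambda_j\ge RK$ on the range of $I-\Pi$. Hence $\|(I-\Pi)b\phi_j\|\le2C_b/R$ for $K\ge1$. For fixed $R$, only $o(n)$ indices remain, by (5.1). Letting $R\to\infty$ proves (5.3) for smooth $b$.

For general $b$, approximate it in $L^2$ by $b'\in C_c^\infty(\Omega)$. By (5.1), $n^{-1}\|(b-b')\Pi\|_{\rm HS}^2$ tends to the mean of $|b-b'|^2$. This proves the claim.

Let $S^{(n)}(t)$ be the Galerkin semigroup on the $2n$-dimensional range of $\operatorname{diag}(\Pi,\Pi)$. Liouville's formula and (5.1) give

$$|\det S^{(n)}(t)|=\exp\Big(-t\sum_{j\le n}\int b|\phi_j|^2\Big)=e^{-tn(\bar b+o(1))}.$$

Both semigroups are contractions. By Duhamel's formula, they differ on this range by at most $t\|(I-\Pi)b\Pi\|_{\rm HS}$ in Hilbert–Schmidt norm. The arithmetic–geometric mean inequality for singular values now gives

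$$|\det S^{(n)}(t)|^{1/(2n)}\le\frac{\|S^{(n)}(t)\|_{\rm HS}}{\sqrt{2n}}\le\|S_b(t)\|+o(1).$$

Let $K\to\infty$ and take $b=\kappa1_\omega$. ∎

**Remark.**

- The lower bounds in Theorems 6 and 8 use only that $A$ is a nonnegative self-adjoint realization of $-\Delta$ with discrete spectrum. They also apply to Neumann and Robin conditions. The upper bounds hold whenever (5.1) does.
- We do not determine when the suprema are attained. On an interval with Dirichlet conditions, that of $J$ is attained only for $L=1/2$ [5, 11].
- The two bounds on $\sup C_T^W$ differ by at most $L/(2\sqrt{\lambda_1})$, uniformly in $T$. They give the optimal growth rate $L/2$, but not the exact value at every finite time.

## 6. A randomized realization and an example

The construction of Section 4 uses very widely separated scales. On a closed manifold, a single scale suffices. Write

$$\mathcal D(\omega)=\sup_\phi\Big|\int_\omega|\phi|^2-L\Big|,$$

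where the supremum runs over all normalized eigenfunctions.

### 6.1. Random cells on a closed manifold

We use two published estimates.

- Normalized eigenfunctions on a closed manifold satisfy $\int_{B(x,\delta)}|\phi|^2\le C\delta$. For $\delta\ge\lambda^{-1/2}$ this is due to Sogge [14]. For smaller $\delta$ it follows from Hörmander's bound $\|\phi\|_\infty^2\le C(1+\lambda)^{(d-1)/2}$.
- Let $Z_i$ be independent centred Hermitian $n\times n$ matrices with $Z_i^2\le Y_i^2$, where the $Y_i$ are fixed. The matrix Hoeffding inequality [16] states that
$$\mathbb P\Big(\Big\|\sum_iZ_i\Big\|>t\Big)\le2n\exp\Big(-\frac{t^2}{8\|\sum_iY_i^2\|}\Big).$$

**Theorem 10.** *Let $\Omega$ be a closed manifold of dimension $d\ge2$. For every small $\delta>0$ there is $\omega\in\mathcal U_L$ with*

$$\operatorname{Per}(\omega)\le C/\delta,\qquad\mathcal D(\omega)\le C\sqrt{\delta\log(1/\delta)}.$$

*Proof.* Put $\eta=\sqrt{\delta\log(1/\delta)}$. Take a maximal $\delta/2$-separated family $(x_i)$, and let

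$$B_i=B(x_i,\delta),\qquad Q_i=B_i\setminus\bigcup_{j<i}\overline{B_j}.$$

There are $O(\delta^{-d})$ such balls, and their doubles have bounded overlap. Let $t_i$ be independent and uniform on $(0,1)$. For fixed $s\in(0,1)$, set

$$X_i=1_{\{t_i<s\}},\qquad\omega_s=\bigcup_{t_i<s}Q_i,\qquad V=\sum_i(X_i-s)1_{Q_i}.$$

We use Proposition 2 with $U=\Omega$ and $\ell$ below the injectivity radius.

**High frequencies.** Choose smooth $\beta_i$ with values in $[0,1]$, equal to $1$ on $B_i$ and supported in $B(x_i,\delta+\delta^3)$. The functions $\chi_i=\beta_i\prod_{j<i}(1-\beta_j)$ sum to $1$. Put $\widetilde V=\sum_i(X_i-s)\chi_i$.

Then $|V-\widetilde V|\le2\theta$, where $\theta$ is a sum of smooth nonnegative bumps supported in the shells $\{|\operatorname{dist}(x_i,\cdot)-\delta|\le2\delta^3\}$. We can arrange that $\theta$ and $\widetilde V$ have $C^m$ norms $O(\delta^{-3m})$.

A geodesic piece of length $\delta$ meets a bounded number of shells. On each shell, $\operatorname{dist}(x_i,\cdot)^2$ ranges over an interval of length $O(\delta^4)$. By strict convexity, the piece spends time $O(\delta^2)$ there. Hence $\|\theta\|_{\rm ray}\le C\delta$.

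For a fixed segment $\gamma$, the weights $w_i=\int_\gamma\chi_i$ satisfy $w_i\le4\delta$ and $\sum w_i\le\ell$, so $\sum w_i^2\le C\delta$. Hoeffding's inequality gives

$$\mathbb P\Big(\Big|\int_\gamma\widetilde V\Big|>C_1\eta\Big)\le2\delta^{cC_1^2}.$$

Since $\widetilde V$ has Lipschitz constant $O(\delta^{-3})$, a net of segments of size polynomial in $1/\delta$ controls all segments up to an error $\delta$. For large $C_1$, we thus have $\|\widetilde V\|_{\rm ray}\le2C_1\eta$ with probability at least $7/8$. Proposition 2 then gives $[V]_k\le C\eta$ for all $k\ge\delta^{-6m-2}$.

**Remaining frequencies.** Let $\Pi$ project onto an eigenspace with $\sqrt\lambda<\delta^{-6m-2}$, and put $Y_i=\Pi1_{Q_i}\Pi$. Then $0\le Y_i\le C\delta$ and $\sum Y_i=\Pi$, so $\|\sum Y_i^2\|\le C\delta$.

The total dimension of these eigenspaces is polynomial in $1/\delta$. By the matrix Hoeffding inequality, $\|\Pi V\Pi\|\le C\eta$ on all of them, with probability at least $7/8$.

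**Adjusting the volume.** We have found $C_2$, independent of $s$, such that

$$\sup_\phi\Big|\int_{\omega_s}|\phi|^2-s\Big|\le C_2\eta$$

with probability at least $3/4$. Choose a realization for which this holds at both values $s_\pm=L\pm C_2\eta$. The constant eigenfunction gives $|\omega_{s_-}|\le L|\Omega|\le|\omega_{s_+}|$.

Add cells of $\omega_{s_+}$ to $\omega_{s_-}$ one at a time, cutting the last one by a ball, until the volume is $L|\Omega|$. The resulting set lies between $\omega_{s_-}$ and $\omega_{s_+}$, so $\mathcal D(\omega)\le2C_2\eta$. Its boundary lies in $O(\delta^{-d})$ spheres of radius at most $\delta$, which gives the perimeter bound. ∎

### 6.2. The round sphere

On the sphere, eigenfunctions concentrate on every great circle. This shows that the exponent in Theorem 10 cannot be improved. The argument is a spherical analogue of Kolountzakis's lower bound for the discrepancy of a needle on a checkerboard [7].

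**Proposition 11.** *On $\mathbb S^2$, if $L\ne1/2$, every $\omega\in\mathcal U_L$ of finite perimeter satisfies $\mathcal D(\omega)\ge c_L\operatorname{Per}(\omega)^{-1/2}$.*

*Proof.* Let $V$ be the even part of $1_\omega-L$. Its values lie in $\{-L,\frac12-L,1-L\}$, so $\|V\|^2\ge c_L'>0$.

Let $FV(\theta)$ be the mean of $V$ on the great circle $\theta^\perp$. The highest-weight harmonics with axis $\theta$ have even densities, proportional to $(1-(x\cdot\theta)^2)^n$. The averages of $V$ against these densities converge to $FV$ in $L^2(d\theta)$. Indeed, this holds for continuous functions, and the averaging operators are contractions. Hence $|FV|\le\mathcal D(\omega)$ almost everywhere.

On harmonics of even degree $n$, the operator $F$ multiplies by the Legendre value $P_n(0)$, and $P_n(0)^2\ge c/(1+n)$. For $0<t\le1$, it follows that

$$\langle V,e^{t\Delta}V\rangle\le Ct^{-1/2}\|FV\|^2.$$

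We also have $\|V-e^{t\Delta}V\|_{L^1}\le C\sqrt t\operatorname{Per}(\omega)$ by [9]. Since $|V|\le1$, these two estimates give

$$c_L'\le C\sqrt t\operatorname{Per}(\omega)+Ct^{-1/2}\mathcal D(\omega)^2.$$

Take $\sqrt t$ to be a small multiple of $1/\operatorname{Per}(\omega)$. The isoperimetric inequality ensures that $t\le1$, and the result follows. ∎
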